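\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\bB{\mathbb{B}}
\def\cS{\mathcal{S}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\lec{\lesssim}
\def\gec{\gtrsim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A Wiener-type criterion for two-phase elliptic measure]{A Wiener-type criterion for the two-phase problem for elliptic measure}
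\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blow-up arguments give necessary conditions for the elliptic measures of two disjoint domains to be mutually absolutely continuous. We give a condition that is both necessary and sufficient. It is the convergence of a Wiener-type series whose terms measure, in capacity, how far the domains are from being the two sides of a level set of a solution. The coefficients may be non-symmetric, and they satisfy no Dini or Carleson condition. We treat:
\begin{enumerate}
\item arbitrary planar domains and arbitrary bounded measurable coefficients;
\item arbitrary domains in $\R^{n+1}$ and coefficients of vanishing mean oscillation at the boundary, for which Azzam and Mourgoglou proved that flat tangent measures are necessary;
\item complementary NTA domains in $\R^{n+1}$ and arbitrary bounded measurable coefficients.
\end{enumerate}
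In the first two cases the level sets are the hyperplanes of a fixed system of harmonic coordinates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Omega^+,\Omega^-\subset\R^{n+1}$, $n\geq1$, be disjoint domains. The two-phase problem asks where on $\partial\Omega^+\cap\partial\Omega^-$ their harmonic or elliptic measures $\omega^+$ and $\omega^-$ are mutually absolutely continuous. For harmonic measure in the plane it was solved by Bishop, Carleson, Garnett and Jones \cite{BCGJ} for simply connected domains, and by Bishop \cite{Bis} for all domains, with a criterion involving capacity. In higher dimensions, Kenig, Preiss and Toro \cite{KPT} proved that mutual absolute continuity forces flat blow-ups in NTA domains. Azzam, Mourgoglou, Tolsa and Volberg \cite{AMT,AMTV} then proved rectifiability in arbitrary domains.

Now let $A$ be a real measurable matrix on $\R^{n+1}$, not necessarily symmetric, with
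\[
\Lambda^{-1}|e|^2\leq Ae\cdot e\quad\text{and}\quad |Ae|\leq\Lambda|e|\qquad\text{for all }e\in\R^{n+1}.
\]
From here on, $\omega^\pm$ is the elliptic measure of $L_A=-\dv(A\nabla)$ in $\Omega^\pm$ with a fixed pole. For $B=B(x,r)$ write
\[
\|f\|_B=\|f\|_{x,r}=\Big(\frac1{|B|}\int_B|f|^2\Big)^{1/2},\qquad \osc(x,r)=\inf_{A_0\text{ constant}}\|A-A_0\|_{x,r}.
\]
We say that $A$ is VMO at $x$ if $\osc(x,r)\to0$ as $r\to0$. Our starting point is the following result.

\begin{theorem}[Azzam and Mourgoglou \cite{AM}]\label{t:AM}
Let $n\geq2$. Suppose that $\omega^+$ and $\omega^-$ are mutually absolutely continuous on a set $E$ of positive measure, and that $A$ is VMO at almost every point of $E$. Then at almost every point of $E$ all tangent measures of $\omega^\pm$ are flat, and $\dim\omega^\pm|_E=n$.
\end{theorem}

In \cite{AM} the oscillation is measured only on $\Omega^+\cup\Omega^-$. We use full balls because we need solutions that cross the boundary. Rectifiability was obtained later by Puliatti \cite{Pul} for H\"older coefficients, and by Merlo, Mourgoglou and Puliatti \cite{MMP} under a Dini-type condition on the mean oscillation. Goering and Skorobogatova \cite{GS} proved flatness for two different operators with quasicontinuous coefficients in NTA domains.

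These results for variable coefficients give necessary conditions. Without a Dini-type hypothesis, a characterization cannot depend on the domains alone. Indeed, the construction of Caffarelli, Fabes and Kenig \cite{CFK} gives a continuous $A$ for which the elliptic measures of two complementary half-planes are mutually singular. We show that there is an exact characterization once flatness is measured in coordinates adapted to the operator.

\subsection{A criterion in arbitrary domains}
Green functions solve the transposed equation. Accordingly, a \emph{solution} will always be a continuous weak solution of $\dv(A^T\nabla w)=0$. In the plane, a solution $w$ locally has a conjugate $\tilde w$, whose gradient is $A^T\nabla w$ rotated by $\pi/2$, and $\Phi_w=w+i\tilde w$ is quasiregular or constant. As in \cite{AlM}, we say that $w$ is \emph{critical} at $x$ if $\Phi_w$ is injective in no neighborhood of $x$.

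\begin{definition}
Let $U=(U_1,\dots,U_{n+1})$ be solutions in an open set containing $E$, and put
\[
V_x=\{e\cdot(U-U(x)):e\in\R^{n+1}\}.
\]
We call $U$ \emph{harmonic coordinates on $E$} in either of the following cases.
\begin{itemize}
\item[(P)] $n=1$, and no function $e\cdot U$ with $e\neq0$ is critical at a point of $E$.
\item[(V)] For each $x\in E$, $A$ is VMO at $x$, and no function $e\cdot(U(y)-U(x))$ with $e\ne0$ is $O(|y-x|^{3/2})$ as $y\to x$.
\end{itemize}
\end{definition}

Such coordinates are always available.

\begin{proposition}\label{p:exist}
If $n=1$, every disc carries harmonic coordinates. For any $n$, the set of points at which $A$ is VMO is a countable union of Borel sets, each carrying harmonic coordinates of type \textup{(V)}.
\end{proposition}

Let $w$ be continuous in a ball $B$ of radius $r$. We measure the failure of $\{w>0\}$ and $\{w<0\}$ to lie in $\Omega^+$ and $\Omega^-$ by
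\begin{gather*}
K_t=\{y\in B\setminus\Omega^+:w(y)>t\}\cup\{y\in B\setminus\Omega^-:w(y)<-t\},\\
b(w,B)=\Big(r^{1-n}\int_0^\infty\capa(K_t,2B)\,t\,dt\Big)^{1/2},
\end{gather*}
where $\capa$ is the variational $2$-capacity. Set
\[
\beta_U(x,r)=\inf_{w\in V_x\setminus\{0\}}\frac{b(w,B(x,r))}{\|w\|_{x,r}},\qquad W_U(x)=\sum_{k\geq k_0}\beta_U(x,2^{-k})^2 .
\]
Only the convergence of the series matters, so $k_0$ is any large integer.

\begin{main}\label{t:main}
Let $\Omega^\pm\subset\R^{n+1}$ be any two disjoint domains, and let $U$ be harmonic coordinates on a Borel set $E\subset\partial\Omega^+\cap\partial\Omega^-$. Then $\omega^+$ and $\omega^-$ are mutually absolutely continuous on $\{x\in E:W_U(x)<\infty\}$ and mutually singular on $\{x\in E:W_U(x)=\infty\}$.
\end{main}

With Proposition \ref{p:exist}, this solves the planar two-phase problem with no hypothesis on the domains and none on $A$ beyond ellipticity. In particular, the coefficients in $\Omega^+$ and in $\Omega^-$ may be unrelated. In higher dimensions it solves the problem on the set where $A$ is VMO.

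For some operators the criterion is purely geometric. Let $W_{\rm id}$ be the series formed with $U(y)=y$, that is, with Euclidean hyperplanes. It does not depend on $A$.

\begin{corollary}\label{c:euclid}
The conclusion of Theorem \ref{t:main} holds with $W_{\rm id}$ in place of $W_U$ for a Borel set $E\subset\partial\Omega^+\cap\partial\Omega^-$ if either
\begin{enumerate}[(a)]
\item $\sum_{k\geq0}\osc(x,2^{-k})^2<\infty$ for every $x\in E$, or
\item $n=1$ and the rows of $A$ are divergence free.
\end{enumerate}
\end{corollary}

Part (a) includes the Laplacian in every dimension. Part (b) needs no continuity, and includes every uniformly elliptic linearized Monge--Amp\`ere operator in the plane.

\subsection{Measurable coefficients in NTA domains}
If both domains are NTA (see \cite{JK}), the VMO hypothesis can be removed in every dimension. We then use all solutions, and ask that those chosen at consecutive scales be close.

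\begin{definition}
Let $B_k=B(x,2^{-k})$. We call $x$ a \emph{nodal point} if for all large $k$ there are solutions $w_k\in W^{1,2}(B_k)$ with $\|w_k\|_{B_k}=1$ and numbers $\lambda_k$ with $\inf_k\lambda_k>0$ such that
\[
\sum_k\Big(b(w_k,B_k)^2+\|w_k-\lambda_kw_{k+1}\|_{B_{k+1}}^2\Big)<\infty .
\]
\end{definition}

\begin{main}\label{t:nta}
Let $\Omega^+$ and $\Omega^-=\R^{n+1}\setminus\overline{\Omega^+}$ be NTA domains, and let $A$ be any uniformly elliptic matrix. Then $\omega^+$ and $\omega^-$ are mutually absolutely continuous on the set of nodal points of $\partial\Omega^+$, and mutually singular on its complement.
\end{main}

We do not treat the case in which $n\geq2$, the domains are arbitrary and the coefficients are merely measurable.

\medskip
\noindent{\bf Discussion of related results.}
The numbers $\beta_U$ are capacitary versions of those of Jones \cite{Jon}, and the second term in the definition of a nodal point resembles the coherence condition of David and Toro \cite{DT}. Blowing up a difference of Green functions goes back to \cite{KT,KPT,AMT,AM}. Improving an approximation by corrected affine functions through compactness is the method of Avellaneda and Lin \cite{AL}. In the plane we build on work on $\sigma$-harmonic maps and linear families of quasiconformal maps \cite{AlM,AN09,BDIS}.

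The principle that square summability governs absolute continuity is Kakutani's \cite{Kak}. See \cite{FKP} for weights, and Orponen \cite{Orp} for pairs of measures on the line. The version we need is Proposition \ref{p:kak}. It uses test functions adapted to $L_A$, and it allows the measures to have different supports. No monotonicity formula or singular integral is used, and the proofs do not rely on Theorem \ref{t:AM}.

\section{Notation}

Constants in $\lec$ and $\approx$ may depend on $n$, $\Lambda$ and the data fixed in the argument at hand, but never on the scale. We write $\bB=B(0,1)$, $w_\pm=\max(\pm w,0)$ and, for a ball $B$ of radius $r$,
\[
[f]_B=\|f\|_B+r\|\nabla f\|_B .
\]
Sobolev functions are taken quasicontinuous, and q.e.\ means outside a set of capacity zero. A function in $W^{1,2}(\R^{n+1})$ belongs to $W_0^{1,2}(O)$ exactly when it vanishes q.e.\ off the open set $O$ \cite[Chapter 4]{HKM}. All balls are small enough that the dilates we use avoid the poles. Sequences indexed by scales start at a large index.

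Let $\mu=\omega^++\omega^-$, fix a Borel version $g$ of $d\omega^+/d\mu$, and put
\[
T=\{x\in\partial\Omega^+\cap\partial\Omega^-:0<g(x)<1\}.
\]
The measures $\omega^\pm$ are mutually absolutely continuous on $T$ and mutually singular off $T$. We shall show that the sets of convergence in Theorems \ref{t:main} and \ref{t:nta} agree with $E\cap T$ and $T$ up to $\mu$-null sets. In particular they are measurable.

\section{Elliptic measures}

\subsection{Green functions and PDE estimates}
We use Caccioppoli's inequality and the De Giorgi--Nash--Moser estimates freely. Let $u^\pm$ be the Green function of $\Omega^\pm$ with the same pole as $\omega^\pm$, extended by zero, and let $u=u^++u^-$. Away from the pole, $u^\pm$ lies in $W^{1,2}_{\rm loc}$, vanishes q.e.\ off $\Omega^\pm$, is a positive solution in $\Omega^\pm$, and satisfies
\begin{equation}\label{e:riesz}
\int\vp\,d\omega^\pm=-\int A^T\nabla u^\pm\cdot\nabla\vp
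\end{equation}
for continuous, compactly supported $\vp\in W^{1,2}$. See \cite{GW,HK,DK} and \cite[Section 4]{AM}; irregular domains are reached by exhaustion. Thus $u^\pm$ is a subsolution with Riesz measure $\omega^\pm$.

Let $\cS^\pm(B)$ be the space of $f\in W^{1,2}(B)$ that vanish q.e.\ off $\Omega^\pm$ and are solutions in $B\cap\Omega^\pm$. For such $f$ the function $|f|$ is a subsolution in $B$, so
\begin{equation}\label{e:moser}
\sup_{B/2}|f|+[f]_{B/2}\lec\|f\|_B .
\end{equation}
For $v\in W^{1,2}(B)$, let $R_Bv$ be the solution in $B$ with $v-R_Bv\in W_0^{1,2}(B)$. Testing with this difference gives
\begin{equation}\label{e:replace}
[v-R_Bv]_B\lec r^{\frac{1-n}2}\sup\Big\{\int A^T\nabla v\cdot\nabla\vp:\vp\in C_c^\infty(B),\ \|\nabla\vp\|_{L^2}\leq1\Big\}.
\end{equation}

\begin{lemma}\label{l:trace}
Let $v$ be a subsolution in $2B$ with $0\leq v\leq M$ and Riesz measure $\nu$. Then $\nu$ does not charge sets of capacity zero, and
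\[
\int_B\vp^2\,d\nu\lec Mr^{n-1}[\vp]_{2B}^2\quad\text{for }\vp\in W^{1,2}(2B).
\]
In particular $\nu(B)\lec Mr^{n-1}$.
\end{lemma}

\begin{proof}
For $\vp\in C_c^\infty(2B)$, Caccioppoli's inequality gives
\[
\int\vp^2\,d\nu\lec\int|\vp||\nabla v||\nabla\vp|\lec M\int|\nabla\vp|^2 .
\]
The lemma follows by density and a cutoff.
\end{proof}

\begin{lemma}\label{l:mass}
Let $v_j\geq0$ be subsolutions in $\bB$, for matrices with a common ellipticity constant, with Riesz measures $\nu_j$. Suppose that $v_j\to v$ in $L^2(\bB)$, where $v$ is continuous, vanishes at $z\in\bB$, and is not identically zero near $z$. Then $\liminf_j\nu_j(B(z,s))>0$ for all small $s>0$.
\end{lemma}

\begin{proof}
Suppose that $\nu_j(B')\to0$ along a subsequence, where $B'=B(z,s)$. By Cauchy--Schwarz, Lemma \ref{l:trace} and \eqref{e:replace}, $[v_j-R_{B'}v_j]_{B'}\to0$. So in $B'$ the function $v$ is a limit of nonnegative solutions, and satisfies Harnack's inequality. This is impossible.
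\end{proof}

\subsection{Capacitary majorants}
We call $\vp\in W^{1,2}(B)$ a \emph{majorant} for $w$ in $B$ if $\vp\geq0$, $w\leq\vp$ q.e.\ in $B\setminus\Omega^+$, and $-w\leq\vp$ q.e.\ in $B\setminus\Omega^-$. Then
\begin{equation}\label{e:majorant}
b(w,B)\approx\inf\{[\vp]_B:\vp\text{ is a majorant for }w\text{ in }B\}.
\end{equation}
To bound the left side, extend $\vp$ to $W_0^{1,2}(2B)$ and use Maz'ya's inequality $\int_0^\infty\capa(\{|\vp|>t\},2B)\,t\,dt\lec\int|\nabla\vp|^2$ \cite[Chapter 2]{Maz}. To bound the right side, take $\vp=\sup_{j\in\mathbb Z}2^{j+1}\vp_j$, where $\vp_j$ is the capacitary potential of $K_{2^j}$ in $2B$.

\begin{lemma}\label{l:compare}
Let $O\subset B$ be open, let $f\in W^{1,2}(O)$ be a solution, and let $0\leq\vp\in W^{1,2}(B)$ satisfy $(|f|-\vp)_+\in W_0^{1,2}(O)$. Then $|f|\leq\vp'$ in $O$ for some $\vp'\geq\vp$ with $[\vp']_B\lec[\vp]_B$.
\end{lemma}

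\begin{proof}
Testing the equation with $\zeta=(\pm f-\vp)_+$ gives $\|\nabla\zeta\|_{L^2}\lec\|\nabla\vp\|_{L^2}$. Take $\vp'=\vp+(|f|-\vp)_+$, with the last term extended by zero.
\end{proof}

\begin{lemma}\label{l:h}
Let $w\in W^{1,2}(B)$ be a solution with majorant $\vp$. Let $h^\pm\in\cS^\pm(B)$ be determined by $h^\pm-(\pm w-\vp)_+\in W_0^{1,2}(B\cap\Omega^\pm)$. Then $h^\pm\geq0$, and $|h^\pm-w_\pm|\leq\vp'$ in $B$ for some $\vp'$ with $[\vp']_B\lec[\vp]_B$.
\end{lemma}

\begin{proof}
The function $f_0=(w-\vp)_+$ vanishes q.e.\ off $\Omega^+$. So $h^+$ exists by the Lax--Milgram theorem, and is nonnegative by the maximum principle. In $O=B\cap\Omega^+$ we have $w\geq-\vp$, hence $|f_0-w|\leq\vp$ and $(|h^+-w|-\vp)_+\leq|h^+-f_0|$. Lemma \ref{l:compare} gives $|h^+-w_+|\leq|h^+-w|\leq\vp'$ in $O$. Off $O$ we have $h^+=0$ and $w_+\leq\vp$. The other sign is the same.
\end{proof}

\section{Square functions and absolute continuity}

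In this section $A$ is arbitrary. We relate the set $T$ to square summable approximation of the Green functions by solutions. Write $M(x,r)=\sup_{B(x,r)}u$.

\begin{proposition}\label{p:mart}
Let $F\subset T$ be compact. Suppose there are $C,\alpha,r_0>0$ such that, for $x\in F$ and $0<s\leq r\leq r_0$,
\begin{equation}\label{e:hyp}
\begin{gathered}
M(x,2r)\leq CM(x,r),\qquad M(x,s)\leq C(s/r)^\alpha M(x,r),\\
r^{n-1}M(x,r)\leq C\mu(B(x,r)).
\end{gathered}
\end{equation}
Then for $\mu$-a.e.\ $x\in F$ there are numbers $t_k\to g(x)$ such that, with $v_k=u^+-t_ku$ and $B_k=B(x,2^{-k})$,
\[
\sum_k\Big(|t_{k+1}-t_k|+\frac{[v_k-R_{B_k}v_k]_{B_k}}{M(x,2^{-k})}\Big)^2<\infty .
\]
\end{proposition}

\begin{proof}
Fix finitely many dyadic lattices such that every ball lies in a cube of comparable size from one of them. In one lattice, let $\mathcal D$ be the family of cubes that meet $F$ and have side length $\ell(Q)$ below a small constant. Let $g_Q$ be the $\mu$-mean of $g$ on $Q$.

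For $P\in\mathcal D$, let $D_P$ equal $g_{P'}-g_P$ on each child $P'\in\mathcal D$ of $P$, $g-g_P$ on the other children, and $0$ off $P$. These functions have mean zero and are orthogonal in $L^2(\mu)$. On $Q\in\mathcal D$ we have $g-g_Q=\sum_{P\subset Q}D_P$, the sum being over $\mathcal D$. Put
\[
a(Q)^2=\frac1{\mu(Q)}\sum_{P\subset Q}\Big(\frac{\ell(P)}{\ell(Q)}\Big)^{\alpha/2}\|D_P\|_{L^2(\mu)}^2 .
\]
Then $\sum_Qa(Q)^2\mu(Q)\lec\sum_P\|D_P\|^2_{L^2(\mu)}<\infty$. So for $\mu$-a.e.\ $x\in F$, in every lattice, $\sum_{Q\ni x}a(Q)^2<\infty$ and $g_Q\to g(x)$ as $Q$ shrinks to $x$. Fix such an $x$, choose $Q_k\supset B_k$ of comparable size, and let $t_k=g_{Q_k}$.

Write $Q=Q_k$, $r=2^{-k}$ and $M=M(x,r)$. For $P\subset Q$ in $\mathcal D$, let $B_P\supset P$ be a ball centered on $F$ with radius comparable to $\ell(P)$. By \eqref{e:hyp}, $\sup_{2B_P}u\lec(\ell(P)/\ell(Q))^\alpha M$. Let $\vp\in C_c^\infty(B_k)$. Against $D_P$ we may subtract from $\vp$ its Lebesgue mean on $2B_P$. Lemma \ref{l:trace}, Poincar\'e's inequality and Cauchy--Schwarz then give
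\begin{align}
\Big|\int\vp\,(g-t_k)\,d\mu\Big|&\lec M^{1/2}\sum_{P\subset Q}\Big(\frac{\ell(P)}{\ell(Q)}\Big)^{\alpha/2}\|D_P\|_{L^2(\mu)}\|\nabla\vp\|_{L^2(2B_P)}\notag\\
&\lec a(Q)\,(M\mu(Q))^{1/2}\|\nabla\vp\|_{L^2}\lec a(Q)Mr^{\frac{n-1}2}\|\nabla\vp\|_{L^2}.\label{e:dual}
\end{align}
By \eqref{e:riesz} and \eqref{e:replace}, $[v_k-R_{B_k}v_k]_{B_k}\lec a(Q_k)M$. Finally apply \eqref{e:dual} for $k$ and $k+1$ to a standard bump supported in $B_{k+1}$ and equal to $1$ on $B_{k+2}$. Its $\mu$-integral is $\gec r^{n-1}M$, so $|t_{k+1}-t_k|\lec a(Q_k)+a(Q_{k+1})$.
\end{proof}

The converse is an entropy estimate. Put $\rho=2^{-10}$.

\begin{proposition}\label{p:kak}
Let $S\subset\partial\Omega^+\cap\partial\Omega^-$ be any bounded set, and let $C_0\geq1$, $r_0>0$. Suppose that for each $x\in S$ and each dyadic $r\leq r_0$ there are a solution $w$ in $B=B(x,r)$, numbers $a^\pm>0$ and $\zeta\in W^{1,2}(B)$ with these properties.
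\begin{enumerate}[(a)]
\item $|u^\pm/a^\pm-w_\pm|\leq\zeta$ in $B$, and the numbers $\gamma(x,r)=[\zeta]_B$ satisfy $\sum_r\gamma(x,r)^2\leq1$.
\item $C_0^{-1}a^\pm\leq\|u^\pm\|_B\leq C_0a^\pm$ and $\omega^\pm(\rho B)\geq C_0^{-1}a^\pm r^{n-1}$.
\item If $y\in\frac12B\cap\supp\mu$ and $|w(y)|<C_0^{-1}$, then
\[
\mu(B(y,\rho r))\geq C_0^{-1}(a^++a^-)r^{n-1}.
\]
\end{enumerate}
Then $0<g<1$ $\mu$-almost everywhere on $\overline S$.
\end{proposition}

\begin{proof}
By symmetry it suffices to prove $g<1$. Let $\delta=\dist(\cdot,S)$ and $r_k=4^{-k}$.

\smallskip
\noindent{\bf Step 1: partitions of unity adapted to $L_A$.}
Let $\{x_i\}_{i\in I_k}$ be a maximal $r_k$-separated subset of $S$. Let $G_i\in W_0^{1,2}(B(x_i,3r_k))$ solve $L_AG_i=r_k^{-2}$ in this ball. Then $G_i$ is continuous, $0\leq G_i\lec1$, and $G_i\geq c>0$ on $B(x_i,2r_k)$. Testing with $\vp^2G_i$ gives
\begin{equation}\label{e:form}
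\int\vp^2|\nabla G_i|^2\lec r_k^{n-1}[\vp]_{B(x_i,3r_k)}^2 .
\end{equation}
Choose a smooth $\Xi:\R\to[0,1]$ equal to $0$ on $(-\infty,c/2]$ and to $1$ on $[c,\infty)$. Choose a smooth $\Theta$ with $\Theta(s)\geq\max(s,\frac12)$ and $\Theta(s)=s$ for $s\geq1$. Set
\[
\psi_i=\frac{\Xi(G_i)}{\Theta\big(\sum_{l\in I_k}\Xi(G_l)\big)},\qquad\chi_k=\sum_{i\in I_k}\psi_i\leq1 .
\]
Then $\psi_i\gec1$ on $B(x_i,2r_k)$. Also $\chi_k=1$ where $\delta<r_k$, and $\chi_k=0$ where $\delta\geq3r_k$. In particular $\chi_k\chi_{k+1}=\chi_{k+1}$.

For $i\in I_k$, write $j\sim i$ if $j\in I_{k+1}$ and $\psi_i\psi_j\not\equiv0$. Put
\[
p_i=\int\psi_i\,d\mu,\qquad p_{ij}=\int\psi_i\psi_j\,d\mu,
\]
and define $m_i,m_{ij}$ in the same way with $\omega^-$ in place of $\mu$. Let
\[
\lambda_i=m_i/p_i\leq1,\qquad m_i^0=\int\psi_i(1-\chi_{k+1})\,d\omega^- .
\]

Choose $y_i\in S\cap B(x_i,6r_k)$ so that $\gamma_i=\gamma(y_i,64r_k)$ is within $r_k$ of the infimum over that set. We claim that
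\begin{equation}\label{e:gammasum}
\sum_k\sum_{i\in I_k}\gamma_i^2p_i<\infty .
\end{equation}
Indeed, if $\chi_N(y)>0$, pick $x\in S$ with $|x-y|<3r_N$. Whenever $k\leq N$, $i\in I_k$ and $\psi_i(y)>0$, we have $\gamma_i\leq\gamma(x,64r_k)+r_k$. By (a), $\sum_k\sum_i\gamma_i^2\psi_i(y)\lec1$ for every $y$. Now integrate.

\smallskip
\noindent{\bf Step 2: comparison of masses.}
Fix $i\in I_k$, and let $w,a^\pm,\zeta$ be the data of $B^*=B(y_i,64r_k)$. Lemma \ref{l:trace} and (b) give $\omega^\pm(\frac14B^*)\lec a^\pm r_k^{n-1}$. For lower bounds, apply (b) at $x_i$ and at $x_j$, $j\sim i$, with radius $128r_k$. These balls contain $B^*$. We obtain
\begin{equation}\label{e:masses}
p_i\approx p_j\approx\mu(B(x_i,9r_k))\approx(a^++a^-)r_k^{n-1},\qquad m_i\approx m_j\approx a^-r_k^{n-1}.
\end{equation}

Let $\psi$ be $\psi_i$, $\psi_j$ or $\psi_i\psi_j$. It is a smooth function, with bounded derivatives, of boundedly many $G_l$ whose balls lie in $B^*$. It does not depend on $G_l$ where $G_l<c/2$. So by the chain rule $L_A\psi$ is a function, and $|L_A\psi|\lec r_k^{-2}+\sum_l|\nabla G_l|^2$. By \eqref{e:riesz}, (a), Cauchy--Schwarz and \eqref{e:form},
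\[
\Big|\frac1{a^\pm}\int\psi\,d\omega^\pm+\int A^T\nabla w_\pm\cdot\nabla\psi\Big|=\Big|\int\Big(\frac{u^\pm}{a^\pm}-w_\pm\Big)L_A\psi\Big|\lec\gamma_ir_k^{n-1}.
\]
The second integral on the left is the same for both signs, because $w$ is a solution. With $\lambda=a^-/(a^++a^-)$ it follows that
\[
\Big|\int\psi\,d\omega^--\lambda\int\psi\,d\mu\Big|\lec\gamma_i\lambda p_i .
\]
Since $\lambda_i\approx\lambda_j\approx\lambda$ by \eqref{e:masses}, we conclude that
\begin{equation}\label{e:twosmall}
|p_{ij}\lambda_i-m_{ij}|\lec\gamma_i\lambda p_i,\qquad\Big|\frac1{\lambda_j}-\frac1{\lambda_i}\Big|\lec\frac{\gamma_i}\lambda .
\end{equation}

\smallskip
\noindent{\bf Step 3: the mass that leaves $S$.}
Let $Z_i=B(x_i,4r_k)\cap\{\delta\geq r_k/8\}$. We claim that
\begin{equation}\label{e:dust}
m_i^0/\lambda_i\lec\gamma_i^2p_i+\mu(Z_i).
\end{equation}
Put $Y=B(x_i,3r_k)\cap\{\delta\geq r_{k+1}\}\cap\supp\omega^-$, so that $m_i^0\leq\omega^-(Y)$. If $|w(y)|<C_0^{-1}$ for some $y\in Y$, then (c) gives
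\[
\mu(Z_i)\geq\mu(B(y,r_k/16))\gec p_i\geq m_i^0/\lambda_i .
\]
Otherwise $|w|\geq C_0^{-1}$ on $Y$. Both Green functions vanish q.e.\ on $\partial\Omega^-$, so $\zeta\geq|w|$ q.e.\ on $Y$. Then Lemma \ref{l:trace} gives $\omega^-(Y)\lec\int_Y\zeta^2\,d\omega^-\lec\gamma_i^2m_i$. This proves \eqref{e:dust}.

\smallskip
\noindent{\bf Step 4: entropy.}
Let $H_k=\sum_{i\in I_k}p_i\log(1/\lambda_i)$. We have $\sum_ip_{ij}=p_j$ and $\sum_jp_{ij}\leq p_i$. Using $\log s\leq s-1$,
\begin{align*}
H_{k+1}-H_k&\leq\sum_{i,j}p_{ij}\Big(\frac{\lambda_i}{\lambda_j}-1\Big)\\
&=\sum_{i,j}(p_{ij}\lambda_i-m_{ij})\Big(\frac1{\lambda_j}-\frac1{\lambda_i}\Big)+\sum_{i,j}m_{ij}\Big(\frac1{\lambda_j}-\frac1{\lambda_i}\Big).
\end{align*}
The first sum in the last line is $\lec\sum_i\gamma_i^2p_i$, by \eqref{e:twosmall}. The second equals
\[
\sum_jp_j-\sum_ip_i+\sum_i\frac{m_i^0}{\lambda_i}\leq\sum_i\frac{m_i^0}{\lambda_i}.
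\]
The sets $Z_i$, over all generations, have bounded overlap. So \eqref{e:gammasum} and \eqref{e:dust} give $\sup_kH_k<\infty$. By Fatou's lemma,
\begin{equation}\label{e:fatou}
\liminf_{k\to\infty}\sum_{i\in I_k}\psi_i(y)\log(1/\lambda_i)<\infty\quad\text{for $\mu$-a.e.\ }y .
\end{equation}
If $y\in\overline S$, then $\sum_i\psi_i(y)=1$. If also $\psi_i(y)>0$, then \eqref{e:masses} gives $\lambda_i\lec\omega^-(B(y,6r_k))/\mu(B(y,6r_k))$. This ratio tends to $1-g(y)$ for $\mu$-a.e.\ $y$. Hence \eqref{e:fatou} forces $g<1$ almost everywhere on $\overline S$.
\end{proof}

\section{Harmonic coordinates}

We use the compactness theorem for $H$-convergence \cite{MT}. Every sequence of matrices with ellipticity $\Lambda$ has a subsequence with an \emph{$H$-limit} $A_\infty$, whose ellipticity depends only on $\Lambda$. In any open set, weak $W^{1,2}_{\rm loc}$ limits of solutions are solutions for $A_\infty$, and the fluxes converge weakly. A limit in $L^2_{\rm loc}$ is the $H$-limit.

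\subsection{VMO coefficients}

\begin{lemma}\label{l:three}
There are $\sigma\in(0,\frac12)$ and $\delta_0>0$ with the following property. If $\osc(x,r)\leq\delta_0$ and $f$ is a solution in $B(x,r)$ with $f(x)=0$, then
\[
\|f\|_{x,\sigma r}\geq\sigma^{3/2}\|f\|_{x,r}\quad\Longrightarrow\quad\|f\|_{x,\sigma^2r}\geq\sigma^{5/4}\|f\|_{x,\sigma r}.
\]
\end{lemma}

\begin{proof}
Suppose first that $A$ is constant, $f(0)=0$, $\|f\|_{0,1}\leq1$ and $\|f\|_{0,\sigma}\geq\sigma^{3/2}$. Since $f$ is linear up to $O(|y|^2)$, for $\sigma$ small we have
\[
\|f\|_{0,\sigma^2}\geq\sigma\|f\|_{0,\sigma}-C\sigma^3>2\sigma^{5/4}\|f\|_{0,\sigma}.
\]
The general case follows by compactness.
\end{proof}

\subsection{Measurable coefficients in the plane}
Let $n=1$. For a solution $w$ vanishing at the center $x$ of a disc, normalize $\Phi_w(x)=0$. Then $w\mapsto\Phi_w$ is linear, and $\Phi_w$ is $K$-quasiregular or zero, with $K=K(\Lambda)$. We use the following standard facts \cite{AIM}.

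Nonconstant quasiregular maps are open and have isolated critical points. If the $w_j$ are locally uniformly bounded, the $\Phi_{w_j}$ form a normal family. Hurwitz's theorem holds, by degree theory: a limit of injective maps is injective or constant, and if the limit is injective, then on any compact subset so are the approximating maps of large index. If $\Phi_w$ is injective in $B(x,2r)$, it is quasisymmetric in $B(x,r)$, and therefore
\begin{equation}\label{e:qs}
\sup_{B(x,r)}|\Phi_w|\lec\|w\|_{x,r/2}.
\end{equation}
By compactness, these facts give $\ve_0>0$ with the following property.
\begin{itemize}
\item[$(*)$] If $f,w$ are solutions vanishing at $x$, $\Phi_w$ is injective in $B(x,2r)$, and $\|f-w\|_{x,r}\leq\ve_0\|w\|_{x,r}$, then $\Phi_f$ is injective in $B(x,r/2)$.
\end{itemize}

The next lemma replaces Taylor's formula. Different elements of $V_x$ may vanish at different rates, but the remainder vanishes faster than all of them.

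\begin{lemma}\label{l:taylor}
There is a function $\eta$, depending only on $\Lambda$, with $\eta(t)\to0$ as $t\to0$ and the following property. Let $V$ be a two-dimensional space of solutions in $B(x,2r)$ vanishing at $x$, with $\Phi_w$ injective for all $w\in V\setminus\{0\}$. Then every solution $f\in L^2(B(x,r))$ with $f(x)=0$ can be written $f=\ell+q$, where $\ell\in V$, $q$ is critical at $x$, and
\[
\|q\|_{x,tr}\leq\eta(t)\|f\|_{x,r}\frac{\|w\|_{x,tr}}{\|w\|_{x,r}}\qquad\text{for }w\in V\setminus\{0\},\ 0<t<1 .
\]
\end{lemma}

\begin{proof}
We may assume $f\notin V$. For each $y\neq x$, some unit vector $q_y$ of the three-dimensional space $\R f+V$ satisfies $\Phi_{q_y}(y)=0$. Any limit of $q_y$ as $y\to x$ is critical at $x$ by Hurwitz's theorem, and so is not in $V$. This gives $f=\ell+q$ with $q\not\equiv0$ critical. By $(*)$, $\|\ell\|_{x,r}\leq\ve_0^{-1}\|f\|_{x,r}$, so $\|q\|_{x,r}\lec\|f\|_{x,r}$. Fix $w$ and put $\kappa(s)=\|q\|_{x,s}/\|w\|_{x,s}$. We must show that $\kappa(tr)/\kappa(r)\to0$ uniformly as $t\to0$.

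We first show that
\begin{equation}\label{e:almostmon}
\kappa(s)\lec\kappa(s')\qquad\text{for }s\leq s'\leq r .
\end{equation}
Normalize $q$ so that $\kappa(s')=\ve_0$. By $(*)$, $\Phi_{w+q}$ is injective in $B(x,s'/2)$. Suppose that $\kappa(s)\to\infty$ along a sequence of examples. Then $s/s'\to0$ by \eqref{e:qs}. Rescale $B(x,s)$ to $\bB$ and divide by $\|q\|_{x,s}$. By \eqref{e:qs}, $\Phi_w\to0$ and a subsequence of $\Phi_{w+q}$ converges to an injective map. Then $\Phi_q$ has the same limit, which contradicts the criticality of $q$.

Now suppose that $\kappa(tr)\geq c\kappa(r)$ along a sequence of examples with $t\to0$. By \eqref{e:almostmon}, $\kappa(s)\lec\kappa(tr)$ for all $s\leq r$. Rescale $B(x,tr)$ to $\bB$, normalize both functions there, and pass to an $H$-limit. We obtain nonzero entire solutions $w,q$ such that $\Phi_w$ is injective, $q$ is critical at $0$, and $\|q\|_{0,R}\lec\|w\|_{0,R}$ for all $R$.

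Let $J$ be the set of $a\in\R$ for which $\Phi_{q+aw}$ is injective in the plane. It is closed, because $q$ is not a multiple of $w$. It does not contain $0$, and by $(*)$ it contains all large $a$. So it has a boundary point $a_0\neq0$. Put $w'=q+a_0w$. If $\|w\|_{0,R}/\|w'\|_{0,R}$ were bounded along a sequence $R\to\infty$, then $(*)$ would put a neighborhood of $a_0$ in $J$. Hence $\|w'\|_{0,R}=o(\|w\|_{0,R})$. But then $(*)$, applied to $q=-a_0w+w'$, shows that $\Phi_q$ is injective. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exist}]
For a ball $D$, let $U^D$ be the vector of solutions with $U^D(y)=y$ on $\partial D$. If $n=1$ and $e\ne0$, the boundary values of $e\cdot U^D$ are unimodal. Hence this function has no critical point in $D$, by \cite[Theorem 2.7]{AlM}; see \cite{AN09,AN18} for non-symmetric matrices.

Now let $A$ be VMO at $x$. Take $r$ small and a rational ball $D$ with $B(x,r)\subset D\subset B(x,2r)$. By \eqref{e:replace} and H\"older continuity, $\|U^D-{\rm id}\|_{x,r}+|U^D(x)-x|=o(r)$. So every $w=e\cdot(U^D-U^D(x))$ satisfies the hypothesis of Lemma \ref{l:three}. Iterating that lemma, we find $m$ such that $\|w\|_{x,s}\geq s^{5/4}|e|/m$ for all $e$ and all $s<1/m$. The sets of VMO points with this property, indexed by $D$ and $m$, are as required.
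\end{proof}

\subsection{The main blow-up lemma}
Let $U$ be harmonic coordinates on $E$. We call a compact set $F\subset E$ a \emph{chart} if for some $r_0,C>0$ the following holds.
\begin{itemize}
\item In case (P), $\Phi_w$ is injective in $B(x,r_0)$ for all $x\in F$ and $w\in V_x\setminus\{0\}$.
\item In case (V), $\osc(x,r)\to0$ uniformly on $F$, and $\|w\|_{x,r}\leq C(r/s)^{3/2}\|w\|_{x,s}$ for $x\in F$, $w\in V_x$ and $s\leq r\leq r_0$.
\end{itemize}

\begin{lemma}\label{l:charts}
Each one-point subset of $E$ is a chart, and countably many charts cover $\mu$-almost all of $E$.
\end{lemma}

\begin{proof}
In case (P), every compact subset is a chart, by Hurwitz's theorem and compactness of the unit circle. In case (V), fix $x\in E$, a unit vector $e$, and $w=e\cdot(U-U(x))$. There are arbitrarily large $k$ with $\|w\|_{x,\sigma^{k+1}}>\sigma^{3/2}\|w\|_{x,\sigma^k}$, since otherwise $w=O(|y-x|^{3/2})$. This inequality is an open condition on $e$, and by Lemma \ref{l:three} it persists for all larger $k$. By compactness it holds for all $e$ and all $k\geq m(x)$. Egorov's theorem and inner regularity finish the proof.
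\end{proof}

\begin{lemma}\label{l:blowup}
Let $F$ be a chart, $x_j\in F$ and $r_j\to0$. Along a subsequence, $A(x_j+r_j\cdot)$ has an $H$-limit $A_\infty$, and $L^2(\bB)$-orthonormal bases of the rescaled spaces $V_{x_j}$ converge locally uniformly to a basis of an $(n+1)$-dimensional space $V$ of entire solutions for $A_\infty$. In case \textup{(V)}, $A_\infty$ is constant and $V$ is the space of linear functions. In both cases the following hold.
\begin{enumerate}[(a)]
\item Each $w\in V\setminus\{0\}$ is the first coordinate of a homeomorphism of $\R^{n+1}$ fixing $0$. It is a similarity in case \textup{(V)} and $K$-quasiconformal in case \textup{(P)}.
\item If $w,w'\in V$ are linearly independent, then $w'\not\equiv0$ on $\bB\cap\{w=0\}$.
\item Let $w\in V$ with $\|w\|_\bB=1$. Let $f\in W^{1,2}(\frac12\bB)$ be bounded, vanish a.e.\ on $\{w\leq0\}$, and be a solution for $A_\infty$ in $\frac12\bB\cap\{w>0\}$. Then for some $c\in\R$,
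\[
|f(y)-cw_+(y)|\leq C\|f\|_{L^\infty}|y|^\alpha w_+(y)\quad\text{in }t_0\bB,
\]
where $C,\alpha,t_0>0$ depend only on $n,\Lambda$. If $f\geq0$ and $f\not\equiv0$ in $t_0\bB$, then $c>0$.
\item If $v\not\equiv0$ is a solution for $A_\infty$ in $\bB$ and $v(0)=0$, there are a zero $z\in\bB$ of $v$ and $w\in V\setminus\{0\}$ with $\|v-(w-w(z))\|_{z,s}=o(\|v\|_{z,s})$ as $s\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rescaled bases are locally bounded, by \eqref{e:qs} or by the definition of a chart. So a subsequence converges. In case (V), the limits solve a constant coefficient equation, vanish at $0$ and grow at most like $|y|^{3/2}$. Hence they are linear, and (a) and (b) are clear.

In case (P), (a) follows from Hurwitz's theorem. For (b), suppose that $w$ and $w'$ have a common zero $y\neq0$. Then a nontrivial combination of $\Phi_w$ and $\Phi_{w'}$ vanishes at $0$ and at $y$, which contradicts its injectivity.

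For (c), change variables by the homeomorphism in (a). This preserves $W^{1,2}_{\rm loc}$ and uniform ellipticity. It turns $f$ and $w$ into solutions in a half-ball of definite size that vanish on its flat part. The boundary Harnack principle says that their quotient is H\"older continuous in a smaller half-ball, and comparable to a constant there if $f\geq0$ \cite{CFMS,Ken,KKPT}. The homeomorphism is H\"older continuous with uniform bounds, so (c) follows.

For (d) in case (V), Hopf's lemma, applied to a ball in $\{v>0\}$ touching $\{v=0\}$, gives a zero where $\nabla v\neq0$. Use Taylor's formula there. In case (P), $v$ has uncountably many zeros and countably many critical points. At a non-critical zero $z$, apply Lemma \ref{l:taylor} to the space $\{w-w(z):w\in V\}$. Then $\ell\neq0$, and $\|q\|_{z,s}=o(\|\ell\|_{z,s})$.
\end{proof}

In particular, for $x\in F$, $w\in V_x$ and $r$ small,
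\begin{equation}\label{e:doubling}
\|w\|_{x,2r}\approx\|w\|_{x,r}\approx\|w_\pm\|_{x,r}.
\end{equation}
Majorants restrict to smaller balls. So \eqref{e:majorant} and \eqref{e:doubling} give
\begin{equation}\label{e:betamon}
\beta_U(x,s)\lec_t\beta_U(x,r)\qquad\text{for }tr\leq s\leq r .
\end{equation}

\subsection{Excess decay}
For $v$ with $\|v\|_{x,r}\ne0$, define
\[
\ex(v,x,r)=\inf_{w\in V_x}\|v-w\|_{x,r}\big/\|v\|_{x,r}.
\]

\begin{lemma}\label{l:excess}
Let $F$ be a chart. There are a dyadic number $\theta<\frac14$ and $\ve_1,c,C>0$ such that the following holds for $x\in F$ and small $r$. If $\ex(v,x,r)\leq\ve_1$, then
\[
c\|v\|_{x,r}\leq\|v\|_{x,\theta r}\leq\tfrac12\|v\|_{x,r},
\]
and for every solution $f$ in $B(x,r/4)$ with $f(x)=0$,
\[
\ex(v,x,\theta r)\leq\tfrac12\ex(v,x,r)+C\|v-f\|_{x,r/4}\big/\|v\|_{x,r}.
\]
\end{lemma}

\begin{proof}
Given $\ve>0$, take $\theta$ small and then $r$ small. For every solution $f'$ in $B(x,r/4)$ vanishing at $x$, there is then $\ell\in V_x$ with
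\begin{equation}\label{e:decay}
\|f'-\ell\|_{x,\theta r}\leq\ve\|f'\|_{x,r/4}\frac{\|w\|_{x,\theta r}}{\|w\|_{x,r}}\quad\text{for all }w\in V_x\setminus\{0\}.
\end{equation}
In case (P) this follows from Lemma \ref{l:taylor} and \eqref{e:doubling}. In case (V) it follows by contradiction from Lemma \ref{l:blowup}: in the limit the last quotient equals $\theta$, while the Taylor remainder is $O(\theta^2)$.

Normalize $\|v\|_{x,r}=1$ and let $w$ be the nearest point of $V_x$. Put $e=\ex(v,x,r)$ and $d=\|v-f\|_{x,r/4}$. By H\"older continuity and \eqref{e:doubling}, $c_\theta\leq\|w\|_{x,\theta r}\leq\frac14$ if $\theta$ is small. For $\ve_1$ small, $\|v\|_{x,\theta r}$ is within a factor $2$ of $\|w\|_{x,\theta r}$. This gives the first claim. With $\ve$ small, \eqref{e:decay} for $f'=f-w$ gives
\[
\|v-w-\ell\|_{x,\theta r}\leq\tfrac14(e+d)\|w\|_{x,\theta r}+C_\theta d,
\]
which gives the second.
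\end{proof}

\begin{lemma}\label{l:linear}
Let $x$ belong to a chart, let $B_k=B(x,\theta^k)$, and let $v_k\in W^{1,2}(B_k)$ with $N_k=\|v_k\|_{B_k}>0$. Suppose that $\ex(v_k,x,\theta^k)\to0$ and that the sequence
\[
a_k=\big([v_k-R_{B_k}v_k]_{B_k}+\|v_{k+1}-v_k\|_{B_{k+1}}\big)\big/N_k
\]
is in $\ell^2$. If $w_k$ is the $L^2(B_k)$-projection of $v_k$ on $V_x$, then $[v_k-w_k]_{B_k/2}/N_k$ is in $\ell^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:excess}, $\frac c2N_k\leq N_{k+1}\leq\frac34N_k$ for large $k$. The solutions $f_k=R_{B_k}v_k$ satisfy $|f_k(x)|\lec N_k\to0$ and
\[
|f_{k+1}(x)-f_k(x)|\lec\|f_{k+1}-f_k\|_{B_{k+1}}\lec(a_k+a_{k+1})N_k .
\]
Hence $|f_k(x)|\lec d_kN_k$, where $d_k=\sum_{j\geq k}(\frac34)^{j-k}a_j$ is in $\ell^2$. Put $e_k=\ex(v_k,x,\theta^k)$. Lemma \ref{l:excess} with $f=f_k-f_k(x)$ gives $e_{k+1}\leq\frac12e_k+Cd_k$, so $(e_k)\in\ell^2$. Caccioppoli's inequality for $f_k-w_k$ gives $[v_k-w_k]_{B_k/2}\lec(e_k+a_k)N_k$.
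\end{proof}

\section{Proof of Theorem \ref{t:main}}

By Lemma \ref{l:charts}, we may replace $E$ by a chart $F$.

\subsection{Mutual absolute continuity implies convergence}
For $x\in T$ put
\[
v^x=u^+-g(x)u=(1-g(x))u^+-g(x)u^- ,
\]
so that $|v^x|\approx u$ with constants depending on $x$. For $\mu$-a.e.\ $x\in T$, the $\mu$-mean of $|g-g(x)|^2$ on $B(x,r)$ tends to $0$, and $\liminf_{r\to0}r^{-n-1}\omega^\pm(B(x,r))>0$. We consider only such points. By Lemma \ref{l:trace},
\begin{equation}\label{e:notfast}
\text{neither }\|u^+\|_{x,r}\text{ nor }\|u^-\|_{x,r}\text{ is }O(r^3).
\end{equation}

\smallskip
\noindent{\bf Step 1.}
We claim that $v=v^x$ and $f_r=R_{B(x,r/4)}v$ satisfy
\begin{equation}\label{e:littleo}
\|v-f_r\|_{x,r/4}+|f_r(x)|=o(\|v\|_{x,r})\qquad\text{as }r\to0 .
\end{equation}
We have $-\int A^T\nabla v\cdot\nabla\vp=\int\vp\,(g-g(x))\,d\mu$. So the bound on the first term follows from Cauchy--Schwarz, Lemma \ref{l:trace} and \eqref{e:replace}.

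Suppose that the bound on the second term fails. By symmetry, assume that $f_r(x)\geq c\|v\|_{x,r}$ along a sequence $r\to0$. Fix $t$ small and then $\ve$ small. Call $s$ \emph{good} if $\|v-a\|_{x,s}\leq\ve a$ for some constant $a>0$. By H\"older continuity of $f_r$, there are arbitrarily small good radii, with $a=f_r(x)$.

If $s$ is good and small, then $\|f_s-a\|_{x,s/4}\lec\ve a$. Hence $f_s(x)\geq a/2$ and, with $\alpha$ the interior H\"older exponent,
\[
\|v-f_s(x)\|_{x,ts}\leq(Ct^\alpha\ve+o(1))a\leq\ve f_s(x).
\]
So $ts,t^2s,\dots$ are all good. In a ball of good radius, the set $\{u^->0\}=\{v<0\}$ occupies a fraction at most $\ve^2$ of the volume. Thus
\[
\|u^-\|_{x,ts}\leq\ve\sup_{B(x,ts)}u^-\leq C\ve\|u^-\|_{x,s}\leq t^3\|u^-\|_{x,s}.
\]
Iterating this contradicts \eqref{e:notfast}.

\smallskip
\noindent{\bf Step 2.}
We claim that for $\mu$-a.e.\ $x\in F\cap T$ there are arbitrarily small $r$ with $\ex(v^x,x,r)<\ve_1$. If not, there are $s_0>0$ and a compact set $F'\subset F\cap T$ of positive measure, on which $g$ is continuous, with
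\begin{equation}\label{e:bad}
\ex(v^y,y,s)\geq\ve_1\qquad\text{for }y\in F',\ s<s_0 .
\end{equation}
Take a $\mu$-density point $x\in F'$ at which \eqref{e:notfast} and \eqref{e:littleo} hold. By \eqref{e:notfast} there are $r_j\to0$ with $\|u\|_{x,8r_j}\lec\|u\|_{x,r_j}$. Rescale $B(x,r_j)$ to $\bB$, divide by $\|u\|_{x,r_j}$, and apply Lemma \ref{l:blowup}. By \eqref{e:littleo}, along a subsequence $v^x$ converges in $L^2(\bB)$ to a solution $v_\infty\not\equiv0$ with $v_\infty(0)=0$. Choose $z$ and $w$ by Lemma \ref{l:blowup}(d).

The rescalings of $u$ converge to a positive combination of $(v_\infty)_+$ and $(v_\infty)_-$. Their Riesz measures are bounded on $\bB$, and by Lemma \ref{l:mass} they are bounded below on each ball around $z$. Since $x$ is a density point, there are $y_j\in F'$ with $(y_j-x)/r_j\to z$.

Now $g(y_j)\to g(x)$, so the rescalings of $v^{y_j}$ also converge to $v_\infty$. Moreover, $w-w(z)$ is a limit of rescaled elements of $V_{y_j}$. So for a fixed small $s$ and large $j$ we have $\ex(v^{y_j},y_j,sr_j)<\ve_1$. This contradicts \eqref{e:bad}.

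\smallskip
\noindent{\bf Step 3.}
Start at a small radius given by Step 2, and iterate Lemma \ref{l:excess} with $f=f_r-f_r(x)$. By \eqref{e:littleo}, the excess stays below $\ve_1$ and tends to $0$. The norm bounds in that lemma extend this to all radii:
\[
\ex(v^x,x,r)\to0\qquad\text{as }r\to0 .
\]
They also give the first two inequalities in \eqref{e:hyp} at $x$, with $\theta^\alpha=\frac12$. Every sequence of normalized rescalings of $u$ at $x$ now has a subsequence converging to a positive combination of $w_+$ and $w_-$, with $w$ as in Lemma \ref{l:blowup}(a). So Lemma \ref{l:mass} gives the third inequality in \eqref{e:hyp}.

The constants $C,r_0$ depend on $x$. However, almost all of $F\cap T$ is a countable union of compact sets on which they are uniform. Hence the conclusion of Proposition \ref{p:mart} holds at $\mu$-a.e.\ $x\in F\cap T$.

Fix such an $x$ and keep only the radii $\theta^k$. Since $t_k\to g(x)\in(0,1)$, the functions $v_k=u^+-t_ku$ satisfy the hypotheses of Lemma \ref{l:linear}. Let $w_k$ be as in that lemma. We have $v_k\leq0$ q.e.\ off $\Omega^+$ and $v_k\geq0$ q.e.\ off $\Omega^-$, so $|v_k-w_k|$ is a majorant for $w_k$. By \eqref{e:majorant} and \eqref{e:doubling}, $\beta_U(x,\theta^k/2)$ is in $\ell^2$. By \eqref{e:betamon}, $W_U(x)<\infty$.

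\subsection{Convergence implies mutual absolute continuity}
The main point is an expansion of the Green functions, valid at every point where the series converges.

\begin{lemma}\label{l:expansion}
Let $x\in F$ and $W_U(x)<\infty$. For each small dyadic $r$ there are $w\in V_x$ with $\|w\|_{x,r}=1$, numbers $a^\pm>0$ and a function $\zeta_r$ such that
\[
|u^\pm/a^\pm-w_\pm|\leq\zeta_r\ \text{ in }B(x,r),\qquad\sum_r[\zeta_r]_{B(x,r)}^2<\infty .
\]
\end{lemma}

\begin{proof}
Let $\tau\leq t_0$ be a small dyadic number, to be fixed in Step 2, and let $B_k=B(x,\tau^k)$. Choose $w_k\in V_x$ with $\|w_k\|_{B_k}=1$, and majorants $\vp_k$ for $w_k$ in $2B_k$, such that $b_k=[\vp_k]_{2B_k}$ is in $\ell^2$. We treat $u^+$; the argument for $u^-$ is the same and uses the same $w_k$. Lemma \ref{l:h} gives $h_k\in\cS^+(B_k)$ with
\begin{equation}\label{e:hk}
|h_k-(w_k)_+|\leq\vp_k',\qquad[\vp_k']_{B_k}\lec b_k .
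\end{equation}

\smallskip
\noindent{\bf Step 1: consecutive scales.}
Put $\lambda_k=\|w_k\|_{B_{k+1}}\approx_\tau1$. We claim that for large $k$,
\begin{equation}\label{e:coherent}
\|w_k/\lambda_k-w_{k+1}\|_{B_{k+1}}\lec b_k+b_{k+1}.
\end{equation}
Let $w,w'\in V_x$ have norm $1$ on a small ball $B$ centered at $x$, with majorants $\vp,\vp'$. Each point lies outside $\Omega^+$ or outside $\Omega^-$. So $\min(w,-w')$ and $\min(w',-w)$ are at most $\vp+\vp'$ q.e. Equivalently,
\begin{equation}\label{e:wedge}
|w-w'|\leq|w+w'|+2(\vp+\vp')\quad\text{q.e.\ in }B .
\end{equation}
It suffices to show that $\ve=\|w-w'\|_B\lec[\vp+\vp']_B$.

If this fails along a sequence of shrinking balls, then after rescaling $(\vp+\vp')/\ve\to0$ in $W^{1,2}(\bB)$. By \eqref{e:wedge}, $w+w'\neq0$. The normalizations of $w+w'$ and $w-w'$ are orthonormal, so along a subsequence they converge to independent $s,d\in V$. By Lemma \ref{l:blowup}(a) and (b), there is a ball in $\bB$ on which $s$ takes both signs and $|d|\geq c>0$.

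This ball contains a fixed cylinder of parallel segments, each of which eventually contains a zero of $w+w'$. By \eqref{e:wedge}, $(\vp+\vp')/\ve$ reaches the value $c/4$ on almost every segment. The one-dimensional Sobolev inequality and Fubini's theorem now contradict its convergence to $0$.

\smallskip
\noindent{\bf Step 2: limits of solutions.}
Let $f_k\in\cS^+(B_k)$ with $\|f_k\|_{B_k}=1$, for $k$ in an infinite set, and rescale $B_k$ to $\bB$. By \eqref{e:moser}, along a subsequence $w_k\to w\in V$ and $f_k\to f$ in $L^2(\frac12\bB)$, with $|f|\lec1$ and $f\in W^{1,2}(\frac12\bB)$. We check that Lemma \ref{l:blowup}(c) applies to $f$.

Where $f_k\neq0$ we have $w_k\geq-\vp_k$, and $\vp_k\to0$. Also $\{w=0\}$ is a null set. So $f=0$ a.e.\ on $\{w\leq0\}$. Next let $B'$ be a ball with closure in $\frac12\bB\cap\{w>0\}$. For large $k$, $\vp_k\geq c>0$ q.e.\ on the part of $B'$ outside the rescaled $\Omega^+$. Hence $|f_k-R_{B'}f_k|\leq C\vp_k$ q.e.\ on that part. Lemma \ref{l:compare} gives $f_k-R_{B'}f_k\to0$ in $L^2(B')$, so $f$ is a solution for $A_\infty$ in $B'$.

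We can therefore fix $\tau$, depending only on $n$ and $\Lambda$, so that the following holds by contradiction. For all large $k$ and all $f\in\cS^+(B_k)$, there is $c\in\R$ with
\begin{equation}\label{e:bhp}
\|f-c(w_k)_+\|_{B_{k+1}}\leq\tfrac14\lambda_k\|f\|_{B_k}.
\end{equation}
By \eqref{e:doubling}, necessarily $|c|\lec\|f\|_{B_k}$.

\smallskip
\noindent{\bf Step 3: contraction.}
For $f\in\cS^+(B_k)$, put
\[
E_k(f)=\inf_{a>0}\|f/a-(w_k)_+\|_{B_k}.
\]
We claim that there are $\ve_2,c_1>0$ such that, for large $k$, $E_k(f)<\ve_2$ implies
\begin{equation}\label{e:contract}
E_{k+1}(f)\leq\tfrac12E_k(f)+C(b_k+b_{k+1})<\ve_2,\qquad\|f\|_{B_{k+1}}\geq c_1\|f\|_{B_k}>0 .
\end{equation}
Suppose that $e=\|f/a-(w_k)_+\|_{B_k}<\ve_2$. The second estimate follows from \eqref{e:doubling}. For the first, apply \eqref{e:bhp} to $f/a-h_k$ and use \eqref{e:hk}. We get
\[
\|f/a-(1+c)(w_k)_+\|_{B_{k+1}}\leq\lambda_k(\tfrac14e+Cb_k),\qquad|c|\lec e+b_k .
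\]
Here $|c|\leq\frac12$ if $\ve_2$ is small and $k$ is large. Divide by $(1+c)\lambda_k$ and use \eqref{e:coherent}.

\smallskip
\noindent{\bf Step 4: starting the iteration.}
Fix one large $k$. After multiplication by a cutoff equal to $1$ on $B_k$, the function $(w_k-\vp_k)_+$ lies in $W_0^{1,2}(\Omega^+)$. So it can be approximated in $W^{1,2}(B_k)$ by nonnegative $f_1\in C_c^\infty(\Omega^+)$. Let $f\in\cS^+(B_k)$ satisfy $f-f_1\in W_0^{1,2}(B_k\cap\Omega^+)$.

For a good enough approximation, $f$ is close to $h_k$, and so $E_k(f)<\ve_2$. By the maximum principle, $0\leq f\leq Nu^+$ for some $N$. Iterating \eqref{e:contract} for $f$ gives $\|u^+\|_{B_j}\gec c_1^j$ for $j\geq k$. Hence $\|u^+\|_{B_{j+1}}\geq\frac12c_1\|u^+\|_{B_j}$ for infinitely many $j$.

Apply Step 2 to $u^+/\|u^+\|_{B_j}$ along these $j$. The limit is nonnegative and is not zero in $\tau\bB$, so the constant $c$ in Lemma \ref{l:blowup}(c) is positive. By \eqref{e:coherent}, for each fixed $m$ the rescaled $w_{j+m}$ converge to $w/\|w\|_{0,\tau^m}$. So along the subsequence,
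\[
\limsup_jE_{j+m}(u^+)\leq C\tau^{\alpha m}/c .
\]
For large $m$ this is less than $\ve_2$. Thus \eqref{e:contract} applies to $u^+$ from some index on, and $E_k(u^+)$ is in $\ell^2$.

Choose $a_k>0$ so that $e_k=\|u^+/a_k-(w_k)_+\|_{B_k}$ is in $\ell^2$. By \eqref{e:moser} for $u^+/a_k-h_k$, and by \eqref{e:hk},
\[
|u^+/a_k-(w_k)_+|\leq C(e_k+b_k)+\vp_k'\quad\text{in }\tfrac12B_k .
\]
For $\tau^{k+1}/2<r\leq\tau^k/2$, restrict this to $B(x,r)$ and renormalize using \eqref{e:doubling}.
\end{proof}

We now check the hypotheses of Proposition \ref{p:kak}. We claim that there is $C_0$, depending only on the chart, with the following property. Suppose that $x\in F$, $r\leq C_0^{-1}$, $w\in V_x$, $\|w\|_{x,r}=1$ and $\|u^\pm/a^\pm-w_\pm\|_{x,r}\leq C_0^{-1}$. Then $C_0^{-1}a^\pm\leq\|u^\pm\|_{x,r}\leq C_0a^\pm$, and
\[
\omega^\pm(B(y,\rho r))\geq C_0^{-1}a^\pm r^{n-1}\quad\text{if }y\in B(x,r/2)\text{ and }|w(y)|<C_0^{-1}.
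\]
The first assertion follows from \eqref{e:doubling}. Suppose that the second fails for a sequence $C_0\to\infty$. After rescaling and passing to a subsequence, $u^\pm/a^\pm\to w_\pm$ for some $w\in V\setminus\{0\}$, and the points $y$ converge to a zero of $w$. By Lemma \ref{l:blowup}(a), $w$ takes both signs near that zero. This contradicts Lemma \ref{l:mass}.

For $2^m\geq C_0$, let $S_m$ be the set of $x\in F$ with $W_U(x)<\infty$ for which the sum in Lemma \ref{l:expansion}, taken over $r\leq2^{-m}$, is defined and at most $C_0^{-2}$. These sets cover $\{x\in F:W_U(x)<\infty\}$. Proposition \ref{p:kak} applies to each of them, so $\mu(\overline{S_m}\setminus T)=0$. This completes the proof of Theorem \ref{t:main}. \qed

\section{Proof of Corollary \ref{c:euclid}}

In case (b), linear functions are solutions. So the coordinates $U^D$ in the proof of Proposition \ref{p:exist} are the identity, and Theorem \ref{t:main} applies directly.

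In case (a), by Proposition \ref{p:exist} we may assume that $E$ carries harmonic coordinates $U$ of type (V). Fix $x\in E$, regard $\{x\}$ as a chart, and let $B_k=B(x,\theta^k)$. For a nonzero affine function $p$ vanishing at $x$, \eqref{e:replace} gives
\[
[p-R_{B_k}p]_{B_k}\lec\osc(x,\theta^k)\|p\|_{B_k}.
\]
Also $\ex(p,x,\theta^k)\to0$, by Lemma \ref{l:blowup}. Apply Lemma \ref{l:linear} with $v_k=p$, for $p$ in a basis. We find that the projections $\pi_k$ onto $V_x$ satisfy
\[
[p-\pi_kp]_{B_k/2}\leq\ve_k\|p\|_{B_k}
\]
for all such $p$, with $(\ve_k)\in\ell^2$. By counting dimensions, $\pi_k$ maps these functions bijectively onto $V_x\setminus\{0\}$ for large $k$.

Adding $|p-\pi_kp|$ to a majorant for either of $p$ and $\pi_kp$ gives a majorant for the other. So $\beta_U(x,\theta^k/2)\lec\beta_{\rm id}(x,\theta^k/2)+\ve_k$, and likewise with the roles reversed. By \eqref{e:betamon}, which also holds for $\beta_{\rm id}$, the series $W_U(x)$ and $W_{\rm id}(x)$ converge together. \qed

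\section{Proof of Theorem \ref{t:nta}}

We recall the boundary estimates in NTA domains \cite{CFMS,JK,Ken}. They do not require symmetry; see \cite{KKPT} and \cite[Section 9]{AM}. There are $t,\alpha>0$ such that the following hold for small balls $B=B(x,r)$ centered in a bounded part of the boundary.
\begin{itemize}
\item[(N1)] $\omega^\pm(2B)\approx\omega^\pm(B)\approx r^{n-1}\|u^\pm\|_B\approx r^{n-1}\sup_Bu^\pm$, and $\sup_{sB}u^\pm\lec s^\alpha\sup_Bu^\pm$ for $s<1$.
\item[(N2)] For $f\in\cS^\pm(B)$, the quotient $f/u^\pm$ has a limit $c(f)$ at $x$, and for $y\in tB\cap\Omega^\pm$,
\[
|c(f)|+\Big(\frac r{|y-x|}\Big)^\alpha\Big|\frac{f(y)}{u^\pm(y)}-c(f)\Big|\lec\frac{\|f\|_B}{\|u^\pm\|_B}.
\]
If $f\geq0$, then $f\approx c(f)u^\pm$ in $tB$.
\end{itemize}

By (N1), Proposition \ref{p:mart} applies to every compact subset of $T$. At a point where its conclusion holds, $\|v_k\|_{B_k}\approx M(x,2^{-k})$ for large $k$. Moreover $|v_k-R_{B_k}v_k|$ is a majorant for $R_{B_k}v_k$. Take $w_k$ to be $R_{B_k}v_k$ normalized, and $\lambda_k$ the ratio of consecutive normalizing factors. This shows that $\mu$-almost every point of $T$ is nodal.

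Conversely, let $x$ be nodal. In what follows, constants may depend on $x$. By \eqref{e:majorant} and Lemma \ref{l:h}, there are nonnegative $h_k^\pm\in\cS^\pm(B_k)$ with $|h_k^\pm-(w_k)_\pm|\leq\vp_k'$, where $[\vp_k']_{B_k}$ is in $\ell^2$. We claim that for large $k$,
\begin{equation}\label{e:nondeg}
c(h_k^\pm)\|u^\pm\|_{B_k}\approx1 .
\end{equation}
The upper bound is in (N2). Suppose that $c(h_k^-)\|u^-\|_{B_k}\to0$ along a subsequence. By (N2), $h_k^-\to0$ on $tB_k$. So a limit $w$ of the rescaled $w_k$ is nonnegative in $t\bB$. It also vanishes on a ball in $t\bB$, because $h_k^+=0$ on the corkscrew balls of $\Omega^-$. By Harnack's inequality for the $H$-limit, $w=0$ in $t\bB$. But $\liminf_k\|w_k\|_{B_{k+m}}\geq(\inf_j\lambda_j)^m>0$ for every $m$, a contradiction. The other sign is the same.

Fix a sign, say $+$, and write $h_k=h_k^+$. By (N2), $Pf=f-c(f)u^+$ is a linear projection on $\cS^+(B_k)$, bounded for $\|\cdot\|_{B_k}$ uniformly in $k$. Put $e_k=\|Ph_k\|_{B_k}$. For fixed $m$, let $\Lambda_k=\lambda_k\cdots\lambda_{k+m-1}$. Since the $\lambda_k$ are bounded above and below, the sequence $d_k=\|h_k-\Lambda_kh_{k+m}\|_{B_{k+m}}$ is in $\ell^2$.

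Applying $c(\cdot)$ and using \eqref{e:nondeg}, we get $\Lambda_k\approx\|u^+\|_{B_{k+m}}/\|u^+\|_{B_k}$ for large $k$, with constants independent of $m$. If $2^{-m}\leq t$, then (N2) for $Ph_k$ gives
\[
\Lambda_ke_{k+m}\leq\|Ph_k\|_{B_{k+m}}+Cd_k\leq C2^{-\alpha m}\Lambda_ke_k+Cd_k .
\]
Choosing $m$ large, we conclude that $(e_k)\in\ell^2$. With $a_k^+=1/c(h_k)$, \eqref{e:moser} gives
\[
|u^+/a_k^+-(w_k)_+|\leq Ce_k+\vp_k'\quad\text{in }B_{k+1}.
\]
The same holds for the other sign.

This is condition (a) of Proposition \ref{p:kak} at $x$, for $r_0$ small. Conditions (b) and (c) follow from \eqref{e:nondeg} and (N1), since both measures are doubling on the common boundary. So the nodal points form a countable union of sets to which Proposition \ref{p:kak} applies. Hence they lie in $T$, up to a $\mu$-null set. \qed

\end{document}
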